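\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cc}{\mathsf c}
\newcommand{\es}{\mathsf s}
\newcommand{\qq}{\mathsf q}
\newcommand{\jj}{\mathsf j}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Exclusion processes without attractivity]{Stationary measures and local equilibrium for exclusion processes without attractivity}
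\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider locally irreducible exclusion processes on $\Z$ with general finite-range rates that preserve the Bernoulli measures and have a nonzero concave flux. We show that every extremal stationary measure is either Bernoulli or a translate of a single blocking measure. The measure is not assumed to be translation invariant, and the dynamics is not assumed to be attractive, reversible or integrable. We deduce that, from arbitrary initial data with a macroscopic profile, the law at one time near one site converges to the Bernoulli measure predicted by the entropy solution. This holds at every continuity point, also after shocks have formed. The main step is to show that a stationary shock would be absolutely continuous with respect to a product measure. For this we use a relative entropy whose weights follow the shock, together with a one-block estimate that has no additive error in the bulk.
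\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}
Two facts about equilibrium underlie the theory of second-class particles in one dimension. The stationary measures can be listed, and a system observed at a late time near a given site is close to one of them. For instance, Drillick and Haunschmid-Sibitz \cite{DHS} use the second fact, proved for the stochastic six-vertex model in \cite{Agg}, to find the law of the speed of a second-class particle. They use a multi-class form of the first to identify the speed process. The proofs of both facts rest on \textbf{attractivity}, the existence of an order-preserving coupling. An arbitrarily small local change of the rates can destroy this property without changing the equilibrium measures. In this paper we prove both facts without it.

Fix $r\geq2$ and call the elements of $\{0,1\}^r$ \textbf{words}. Fix rates $\cc(\xi,\xi')\geq0$ that vanish unless $\xi$ and $\xi'$ are distinct words with the same number of ones. We study the Markov process $\eta_t\in\{0,1\}^\Z$ in which, for each $x$, the word in the \textbf{window} $\{x+1,\dots,x+r\}$ changes from $\xi$ to $\xi'$ at rate $\cc(\xi,\xi')$. Such a change is a \textbf{move}. Let $\nu_\rho$ be the Bernoulli product measure of density $\rho$. The \textbf{flux} is the polynomial
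\[
f(\rho)=\nu_\rho(\jj),\qquad \jj(\xi)=\sum_{\xi'}\cc(\xi,\xi')\sum_{k=1}^r k\,(\xi'_k-\xi_k).
\]
We assume throughout:
\begin{itemize}
\item[(A1)] The measures $\nu_\rho$ are stationary.
\item[(A2)] For some $k_0$, in every word with $\xi_{k_0}\xi_{k_0+1}=10$ these two letters can be exchanged by a sequence of moves of positive rate.
\item[(A3)] The flux is concave on $[0,1]$ and not identically zero.
\end{itemize}
The same process can be described with larger windows, so (A2) only asks that a step to the right can be carried out locally. As $f$ is a polynomial with $f(0)=f(1)=0$, it is strictly concave and $f'(0)>0>f'(1)$.

The asymmetric simple exclusion process (ASEP) satisfies these assumptions. For another example, let $10\to01$ at rate $1$, and let $0010\to0100$ and $1101\to1011$ at rate $b\in(0,\frac13]$. The added moves satisfy \eqref{eq:div} below with $g=b\ind_{\{010,101\}}$, which gives (A1). The flux $\rho(1-\rho)(1+b(2\rho-1))$ is concave. This process is not attractive: site $0$ is filled at rate $b$ if only site $1$ is occupied, and at rate $0$ if sites $1$ and $2$ are.

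Let $\Xi_k$ be the countable set of configurations obtained from $\ind_{x>k}$ by permuting finitely many sites. A stationary probability measure on $\Xi_k$ is called a \textbf{blocking measure}.

\begin{theorem}[Classification of Stationary Measures]\label{thm:main}
Each $\Xi_k$ carries at most one blocking measure, and these are translates of one another. The extremal stationary measures are exactly the $\nu_\rho$, $\rho\in[0,1]$, together with the blocking measures if they exist.
\end{theorem}

For ASEP this is Liggett's theorem \cite{Lig}. It was extended to general jump kernels by Bramson, Liggett and Mountford \cite{BLM}, which is the closest earlier result. There are versions for multilane exclusion \cite{ABBS} and for stochastic vertex models \cite{Lin}. These proofs rely on order-preserving couplings. Entropy methods need no coupling, but their classical scope is translation-invariant measures or reversible dynamics \cite{Geo,KL}.

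We do not decide in general whether blocking measures exist; see \cite{BM} for the attractive case. In the example above they are the point masses at the configurations $\ind_{x>k}$.

\subsection{The height function and local equilibrium}
The \textbf{height function} is defined by $h_0(0)=0$ and $h_t(x-1)-h_t(x)=\eta_t(x)$, and by letting $h_t(x)-h_0(x)$ be the net number of particles that have crossed the bond $(x,x+1)$ to the right. We interpolate linearly in $x$. Let $G(t,x)=\max_{\rho\in[0,1]}\{tf(\rho)-x\rho\}$. For a function $h$ with slopes in $[-1,0]$ the Hopf--Lax formula is
\begin{equation}\label{eq:HL}
S_th(x)=\min_{y\in\R}\{h(y)+G(t,x-y)\}
=\min_{\rho\in[0,1]}\big\{h(x-tf'(\rho))+t(f(\rho)-\rho f'(\rho))\big\}.
\end{equation}
The two minima agree because $G(t,\cdot)$ has slope $-1$ to the left of $tf'(1)$ and slope $0$ to the right of $tf'(0)$.

For a profile $H_0$, the function $\rho(t,x)=-\partial_xS_tH_0(x)$ is the entropy solution of $\partial_t\rho+\partial_xf(\rho)=0$. Let $\cR(t,x)$ be the intersection of the essential ranges of $\rho$ over all neighborhoods of $(t,x)$.

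\begin{theorem}[Pointwise Local Equilibrium]\label{thm:local}
Let $\eta^N$ be copies of the process, with any initial laws such that $h^N_0(Nx)/N\to H_0(x)$ in probability for every $x$. Let $t_N/N\to t>0$ and $x_N/N\to x$, with $x_N\in\Z$. If $\rho$ is continuous at $(t,x)$, then $\eta^N_{t_N}(x_N+\cdot)$ converges in law to $\nu_{\rho(t,x)}$.

At a general point, every subsequential limit is a mixture of the $\nu_u$ with $u\in\cR(t,x)$ and of blocking measures. The latter can occur only if $\{0,1\}\subset\cR(t,x)$.
\end{theorem}

There is no averaging over space or time here, and the initial data may be deterministic. For attractive systems such statements were proved in \cite{Lan,BaM,Agg}; see \cite{Rez} for the hydrodynamic limit. Without attractivity, Yau's method \cite{Yau,TV} gives an averaged statement, as long as the solution is smooth and the initial law is close to a product measure. Fritz and T\'oth \cite{FT} pass through shocks by adding a diverging symmetric part to the dynamics.

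We say that $\eta$ has \textbf{densities} $(\rho_-,\rho_+)$ if $-h(x)/x\to\rho_\pm$ as $x\to\pm\infty$. Theorem~\ref{thm:local} applied to a rarefaction fan gives the following.

\begin{corollary}\label{cor:fan}
Let $\eta_0$ be any configuration with densities $\rho_-\geq\rho_+$. For $a\in\R$, let $\rho(a)$ maximize $f(\rho)-a\rho$ over $[\rho_+,\rho_-]$. Then $\eta_t(\lfloor at\rfloor+\cdot)$ converges in law to $\nu_{\rho(a)}$. In particular, $\eta_t$ converges in law to $\nu_\rho$ from every configuration with densities $(\rho,\rho)$.
\end{corollary}

This contains a form of the Ferrari--Kipnis law \cite{FK} for the speed of a second-class particle. Take $\eta_0=\ind_{x<0}$ and $\widetilde\eta_0=\ind_{x\leq0}$. By translation invariance of the rates,
\[
\sum_{y\geq at}\big(\E\widetilde\eta_t(y)-\E\eta_t(y)\big)=\E\eta_t(\lceil at\rceil-1)\longrightarrow\rho(a).
\]
In an attractive system the left side is the probability that the second-class particle has speed at least $a$. So the mean response to one added particle obeys the same law when no such particle can be defined.

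\subsection{Proof Ideas}
A hydrodynamic limit alone gives neither theorem. It does not see a single site, and the conservation law has standing shocks between any two densities $\rho_-<\rho_+$ with $f(\rho_-)=f(\rho_+)$. We must show that the particle system cannot hold such a shock in place, unless the densities are $(0,1)$. There are two ingredients.

\subsubsection{The State at Infinity}
The first is the main step of the paper.

\begin{theorem}\label{thm:infinity}
Let $\mu$ be an extremal stationary measure. There are constants $\rho_-\leq\rho_+$ with $f(\rho_-)=f(\rho_+)$ such that $\mu$-a.e.\ configuration has densities $(\rho_-,\rho_+)$. Moreover:
\begin{itemize}
\item[(a)] If $\rho_-=\rho_+$, then $\mu=\nu_{\rho_+}$.
\item[(b)] If $0<\rho_-<\rho_+<1$, then $\mu$ is absolutely continuous with respect to the product measure $\pi$ with density $\rho_-$ on $x\leq0$ and $\rho_+$ on $x>0$.
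\item[(c)] If $(\rho_-,\rho_+)=(0,1)$, then $\mu$ is carried by $\bigcup_k\Xi_k$.
\end{itemize}
\end{theorem}

These cases are exhaustive because $f>0$ on $(0,1)$.

\subsubsection{Tail Bounds for the Height Function}
The second ingredient plays the role of the effective hydrodynamic estimates of \cite{ACG,DHS}, which are much sharper but come from exact formulas. We use it as a tool, and include a proof because we know no published reference for non-attractive rates.

\begin{proposition}\label{prop:effective}
Let $\alpha=1/500$. For every initial configuration and every $T\geq1$,
\[
\Pb\Big[\sup_{0\leq s\leq t\leq T,\ |x|\leq T}|h_t(x)-S_{t-s}h_s(x)|>T^{1-\alpha}\Big]\leq Ce^{-T^{1/3}}.
\]
\end{proposition}

\subsubsection{Proof Sketch}
The errors in Proposition~\ref{prop:effective} are summable over scales. We can therefore pass information about the density from the macroscopic scale down to any fixed scale. Under an extremal stationary measure, this shows that the configuration is either flat or a single sharp shock that moves slowly.

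Next we write relative entropy as a sum over sites, conditioning each site on everything to its left. This sum still dissipates after its terms are multiplied by random weights, provided each weight is known from the left. We take weights that switch on at distance of order $L$ to the right of the shock. Characteristics there point towards the shock, so entropy leaves the weighted region, and very little enters from infinity. This bounds the entropy per site by $CL^{-2}$, which is summable and gives (b). Such a small bound needs a one-block estimate whose error is a small multiple of the entropy itself. Finally, (b) forces $\mu$ to overlap with its own translate, which is impossible.

Several ideas come from earlier work. Entropy dissipation and relative entropy are used as in \cite{GPV,Yau}. Moving the weights with the shock is suggested by the shifts in the stability theory of conservation laws \cite{Leg,KV}. In Proposition~\ref{prop:effective} the weights depend on the height, which adapts the test functions of De Lellis, Otto and Westdickenberg \cite{DOW}. That limits in time are stationary is due to Mountford \cite{Mou} and Ram\'irez and Varadhan \cite{RV}.

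\subsection{Structure}
Section~\ref{sec:entropy} contains the entropy estimates. Section~\ref{sec:main} deduces the main theorems from Theorem~\ref{thm:infinity}, which is proved in Section~\ref{sec:infinity}. Both sections use hydrodynamic events, whose probabilities are bounded in Section~\ref{sec:events}. Section~\ref{sec:effective} proves Proposition~\ref{prop:effective} and uses only Section~\ref{sec:entropy}.

\subsection{Notation}
We write $\llbracket a,b\rrbracket=[a,b]\cap\Z$ and $\Lambda=1+\max_{[0,1]}|f'|$. The $\ell^1$ norm is $\|\cdot\|$, and $\nu_\rho$ also denotes Bernoulli measure on a finite set of sites. Positive constants $c,C$ may change from line to line. They depend on the rates, and on $\mu$ whenever a stationary measure has been fixed. All processes are built from Poisson clocks, one for each window and move.

\section{Weighted relative entropy and some properties of the dynamics}\label{sec:entropy}

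Let $\cL_x$ be the part of the generator that acts on the window $\{x+1,\dots,x+r\}$, which we call window $x$. Put $\lambda(u)=\log\frac u{1-u}$. The relative entropy of one Bernoulli variable and its flux are
\[
\es(u|v)=\int_v^u(\lambda(a)-\lambda(v))\,da,\qquad \qq(u|v)=\int_v^u(\lambda(a)-\lambda(v))f'(a)\,da.
\]
The following consequence of (A1) is standard; compare \cite{TV}.

\begin{lemma}\label{lem:div}
There is a function $g$ on $\{0,1\}^{r-1}$ such that
\begin{equation}\label{eq:div}
\sum_{\xi'}\big(\cc(\xi',\xi)-\cc(\xi,\xi')\big)=g(\xi_1,\dots,\xi_{r-1})-g(\xi_2,\dots,\xi_r).
\end{equation}
With $\bar g(u)=\nu_u(g)$ we have
\begin{equation}\label{eq:q}
\qq(u|v)=(\lambda(u)-\lambda(v))f(u)+\bar g(u)-\bar g(v).
\end{equation}
\end{lemma}

\begin{proof}
Let $e_x$ be the left side of \eqref{eq:div}, evaluated in window $x$. Then $\nu_u(\cL_xF)=\nu_u(e_xF)$ for local $F$. Expand $e_0$ in the characters $\chi_A=\prod_{k\in A}(2\xi_k-1)$. It has mean zero, and stationarity of $\nu_{1/2}$ says that its coefficients sum to zero over the translates of each $A$. So $e_0$ is a combination of the differences $\chi_A-\chi_{A+1}$ with $A\subset\llbracket1,r-1\rrbracket$. This is \eqref{eq:div}.

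Taking $F=\sum_kk\xi_k$ gives $f(u)=\nu_u(e_0F)=-\mathrm{Cov}_{\nu_u}(g,\xi_1+\dots+\xi_{r-1})=-\bar g'(u)/\lambda'(u)$. Integration by parts gives \eqref{eq:q}.
\end{proof}

We write $g_x=g(\eta(x+1),\dots,\eta(x+r-1))$, so that $\nu_u(\cL_xF)=\nu_u((g_x-g_{x+1})F)$.

\subsection{The finite system}
The \textbf{finite system} lives on $\llbracket-n+1,n\rrbracket$ and uses only the \textbf{active} windows $-n\leq x\leq n-r$. Sites outside are regarded as empty. Influence spreads at bounded speed. Hence, if $n\geq C_0T$ with $C_0$ large, the finite and infinite systems agree on $[-n/2,n/2]$ up to time $T$, with probability at least $1-Ce^{-cn}$.

We allow an auxiliary variable $Y\in\llbracket-n,n\rrbracket$ that jumps by $\pm1$ at rates at most $1$, which may depend on $\eta$. The initial law of $(Y,\eta)$ will always have full support, so the same is true at all times. Let $\F_x$ be generated by $Y$ and the $\eta(y)$ with $y\leq x$, all at the time under consideration.

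\begin{definition}
A \textbf{weight} is a family of positive variables $\psi_x$, $|x|\leq n$, where $\psi_x$ is a function of $Y$ and of the number of particles at or to the left of $x$. It is \textbf{$\theta$-regular} if $|\log(\psi_{x+1}/\psi_x)|\leq\theta$. For a family of random variables $b_x$ we put
\[
\av b_\psi=\sum_{x=-n}^{n-1}\E[\psi_xb_x],\qquad \partial(\psi)=\E[\psi_{-n}+\psi_n].
\]
\end{definition}

Fix a block length $\ell\geq2r$. In this section $\psi$ is $\theta$-regular with $\theta\ell\leq1$, so weights at distance $O(\ell)$ are comparable. Let $p_x$, $P_x$ and $P_x^+$ be the conditional laws, given $\F_x$, of the next $2r$, $\ell$ and $\ell+r$ sites. Put
\begin{gather*}
u_x=\E[\eta(x+1)|\F_x],\qquad d_x=\|p_x-\nu_{u_x}\|,\qquad \bar\eta_x=\frac1\ell\sum_{k=1}^\ell\eta(x+k),\\
a_x=\max_\sigma\sum_\zeta\Big(\sqrt{P_x(\zeta)}-\sqrt{P_x(\sigma\zeta)}\Big)^2,\qquad
D_x=\sum_{\xi,\xi',\zeta}\cc(\xi,\xi')\,\Phi\big(P^+_x(\xi\zeta),P^+_x(\xi'\zeta)\big).
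\end{gather*}
Here $\zeta\in\{0,1\}^\ell$, the maximum is over permutations of $\ell$ sites, and
\[
\Phi(a,b)=a\log(a/b)-a+b\geq(\sqrt a-\sqrt b)^2.
\]
We set $D_x=0$ if window $x$ is not active. Thus $a_x$ measures the failure of exchangeability and $D_x$ is the entropy dissipated in window $x$. Exchanging site $x+1$ with another site shows that
\begin{equation}\label{eq:exch}
\big|u_x-\E[\eta(z)|\F_x]\big|\leq\sqrt{a_x}\quad(x<z\leq x+\ell),\qquad
\big|u_x-\E[\bar\eta_x|\F_x]\big|\leq\sqrt{a_x}.
\end{equation}

The next proof is a quantitative form of the martingale proof of de Finetti's theorem.

\begin{lemma}[One-Block Estimate]\label{lem:block}
For every constant $v\in[0,1]$,
\begin{align}
\av a_\psi&\leq C\ell^5\av D_\psi+C\ell\,\partial(\psi),\label{eq:a}\\
\av{d^2}_\psi&\leq C\ell^{-1}\av{(u-v)^2}_\psi+C\ell^5\av D_\psi+C\ell\,\partial(\psi).\label{eq:d}
\end{align}
\end{lemma}

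\begin{proof}
Sites within $3\ell$ of the ends contribute at most $C\ell\,\partial(\psi)$. For any other $x$, let $a_{x,j}$ be the sum in the definition of $a_x$ for the transposition $\sigma$ of the sites $x+j$ and $x+j+1$. Then
\[
\E[\psi_xa_{x,j}]=\sum_{Y,\zeta}\psi_x\big(\sqrt{\Pb(Y,\zeta)}-\sqrt{\Pb(Y,\sigma\zeta)}\big)^2,
\]
where $\zeta$ now runs over configurations of all sites up to $x+\ell$. Put $y=x+j-k_0$ and bound $\psi_x$ by $C\psi_y$. The sum can only increase if $\zeta$ includes all sites up to $y+\ell+r$. By (A2) and the triangle inequality it is then at most $C\E[\psi_yD_y]$. Every permutation is a product of at most $\ell^2$ adjacent transpositions, so $a_x\leq\ell^4\sum_ja_{x,j}$. This gives \eqref{eq:a}.

Next, $M_y=\E[\eta(x+\ell)|\F_y]$, $x\leq y<x+\ell$, is a martingale that ends at $u_{x+\ell-1}$. By orthogonality of its increments and \eqref{eq:exch},
\[
\sum_{y=x}^{x+\ell-2}\E[\psi_x(u_{y+1}-u_y)^2]\leq 3\,\E[\psi_x(u_{x+\ell-1}-v)^2]+6\sum_{y=x}^{x+\ell-1}\E[\psi_xa_y].
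\]
Sum over $x$ and divide by $\ell$. Coupling the sites one at a time gives $d_x\leq2\sum_{j<2r}\E[\,|u_{x+j}-u_x|\,|\F_x]$. Together with \eqref{eq:a}, these bounds give \eqref{eq:d}.
\end{proof}

\subsection{Entropy production}
For $v\in(0,1)$ define a function of $(Y,\eta)$ by
\[
i^v_x=\log\frac{\nu_{u_x}(\eta(x+1))}{\nu_v(\eta(x+1))}.
\]
Then $\E[i^v_x|\F_x]=\es(u_x|v)$. This function depends on time through $u_x$, but its time derivative has conditional mean zero given $\F_x$. That derivative therefore never contributes to $\frac d{dt}\av{i^v}_\psi$.

\begin{lemma}[Weighted Entropy Production]\label{lem:production}
Let window $x$ be active, and let $v_y\in(0,1)$ be numbers with $v_x=\dots=v_{x+r-1}=v$. Then
\[
\E\,\cL_x\sum_y\psi_yi_y^{v_y}\leq-e^{-2}\E[\psi_xD_x]+\E[\psi_x(g_x-g_{x+1})]+\sum_{j=1}^{r-1}\E\,\cL_x\big[(\psi_{x+j}-\psi_x)i^v_{x+j}\big].
\]
\end{lemma}

\begin{proof}
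A move in window $x$ changes neither $\psi_x$ nor the terms with $y<x$. Let $p$ be the conditional law of the window given $\F_x$, and put $D(p)=\sum\cc(\xi,\xi')\Phi(p(\xi),p(\xi'))$. We have $i^v_x+\dots+i^v_{x+r-1}=\log(p(\xi)/\nu_v(\xi))$, and moves preserve $\nu_v(\xi)$. So \eqref{eq:div} gives
\[
\E\big[\cL_x(i^v_x+\dots+i^v_{x+r-1})\big|\F_x\big]=-D(p)+\E[g_x-g_{x+1}|\F_x].
\]
The rest of the terms with $x\leq y<x+r$ form the last sum in the statement.

Now let $y\geq x+r$. A move changes neither $\psi_y$ nor $\eta(y+1)$, and its rate is $\F_y$-measurable. If it changes $u_y$ to $u'_y$, the change of $i_y^{v_y}$ has conditional mean $-\es(u_y|u'_y)\leq0$. We drop the terms with $y\geq x+\ell+r$ and use $\psi_y\geq e^{-2}\psi_x$ in the others. By the chain rule for relative entropy, these terms together with $D(p)$ add up to $D_x$.
\end{proof}

The proof also shows that $D(p)\leq D_x$. The next lemma controls the logarithms in the last sum of Lemma~\ref{lem:production}.

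\begin{lemma}\label{lem:holder}
Let $v\in[\eps,1-\eps]$ and $0\leq j<r$, and let $\chi$ be a function on words with $|\chi|\leq1$. For a positive law $p$ on words put $\iota(\xi)=\log\big(p(\xi_{j+1}|\xi_1,\dots,\xi_j)/\nu_v(\xi_{j+1})\big)$ and
\[
R(p)=\sum_{\xi,\xi'}p(\xi)\cc(\xi,\xi')\big(\chi(\xi')\iota(\xi')-\chi(\xi)\iota(\xi)\big).
\]
Then $R(\nu_u)$ extends continuously to $u\in[0,1]$, it is bounded by $C/\eps$, and
\[
|R(p)-R(\nu_u)|\leq CD(p)+C\eps^{-1}\|p-\nu_u\|^{1/2}.
\]
\end{lemma}

\begin{proof}
The terms containing $\log\nu_v$ are linear in $p$ with coefficients $O(1/\eps)$. The others are bounded multiples of $a\log b$. Here $a=p(\xi)$, and $b$ is the probability of a prefix of a word $\xi''$, where $\xi''=\xi$ or $\cc(\xi,\xi'')>0$.

The function $F(a,b)=a\log\max(b,a/e)$ is H\"older continuous of order $\frac12$ on $[0,1]^2$. If $p=\nu_u$, then $b\geq a$ and $F(a,b)=a\log b$. For general $p$ we have $b\geq p(\xi'')$, and hence $0\leq F(a,b)-a\log b\leq\Phi(p(\xi),p(\xi''))\leq CD(p)$.
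\end{proof}

\begin{lemma}\label{lem:total}
For the constant weight $1$ and every $\ell$, we have $\int_0^T\av D_1\,dt\leq C(n+T)$.
\end{lemma}

\begin{proof}
Let $\mu_t$ be the law of $(Y,\eta)$. The quantity $\E\log\mu_t(Y,\eta)$ lies in $[-Cn,0]$. By Lemma~\ref{lem:production}, moves contribute at most $-e^{-2}\av D_1+C$ to its derivative. Since $\log z\leq z$, the jumps of $Y$ contribute at most $2$.
\end{proof}

\section{From the state at infinity to the proofs of the main theorems}\label{sec:main}

\begin{lemma}\label{lem:null}
Let $\mu$ be stationary and $\cc(\xi,\xi')>0$. Restrict $\mu$ to the event that window $x$ shows $\xi$, and change this word to $\xi'$. The resulting measure is absolutely continuous with respect to $\mu$.
\end{lemma}

\begin{proof}
Take $n=\lceil C_0T\rceil$. Start the finite system, without $Y$, from $\mu$ with probability $1-e^{-T}$ and from the uniform law otherwise. By Lemma~\ref{lem:total}, the time average of $\E D_x$ is at most $C$ for every $\ell$. The function $\Phi$ is convex, homogeneous and lower semicontinuous. We may therefore pass to the marginal on a fixed interval $I$ containing the window, and let $T\to\infty$. This gives
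\[
\sum_\zeta\Phi(\mu_I(\zeta),\mu_I(\zeta'))\leq C,
\]
where $\zeta$ runs over configurations on $I$ that show $\xi$, and $\zeta'$ is the result of the move. The bound does not depend on $I$. So the densities of the new measure with respect to $\mu$ on finite intervals are uniformly integrable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that case (b) of Theorem~\ref{thm:infinity} cannot occur. Suppose $\mu$ is such a measure, and let $\mu'$ be its translate by one site. Then $\mu'$ is extremal with the same densities, so $\mu,\mu'\ll\pi$. A translation-invariant measure has equal densities on the two sides, so $\mu'\neq\mu$. The minimum of two stationary measures is stationary, so distinct extremal measures are mutually singular. Thus the sets $\mathsf S=\{d\mu/d\pi>0\}$ and $\mathsf S'=\{d\mu'/d\pi>0\}$ satisfy $\pi(\mathsf S\cap\mathsf S')=0$.

Local changes preserve $\pi$-null sets. By Lemma~\ref{lem:null} and (A2), the set $\mathsf S$ is therefore closed under the exchanges $10\to01$, up to a null set. For a configuration $\zeta$ on $\llbracket-k,k\rrbracket$, let $\zeta^*$ have the same number of particles, packed to the right. Since $\pi$ is a product measure,
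\begin{equation}\label{eq:sort}
\pi(\mathsf S|\zeta^*)\geq\pi(\mathsf S|\zeta),
\end{equation}
and the same holds for $\mathsf S'$.

By martingale convergence there are configurations $\zeta_0,\zeta_0'$ on a common finite interval with $\pi(\mathsf S|\zeta_0)>0.9$ and $\pi(\mathsf S'|\zeta'_0)>0.9$. Take $k$ large. Under $\pi(\cdot|\zeta_0)$, the configuration $\zeta$ on $\llbracket-k,k\rrbracket$ satisfies $\pi(\mathsf S|\zeta)>\frac12$ with probability at least $0.8$. The same holds for $\zeta'_0$ and $\mathsf S'$. Under the two conditionings, the number of particles in $\llbracket-k,k\rrbracket$ is the same sum of two binomial variables plus two fixed constants. These two laws are close in total variation for large $k$. So there are $\zeta,\zeta'$ with equally many particles such that $\pi(\mathsf S|\zeta)>\frac12$ and $\pi(\mathsf S'|\zeta')>\frac12$. By \eqref{eq:sort}, $\pi(\mathsf S\cap\mathsf S'|\zeta^*)>0$, a contradiction.

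Each $\Xi_k$ is closed under the dynamics, so in case (c) the measure $\mu$ is carried by one of them. By (A2), the configuration $\ind_{x>k}$ can be reached from every state of $\Xi_k$. Hence this countable chain has at most one stationary law, which is extremal if it exists. Translations permute the $\Xi_k$. Finally, almost every extremal component of $\nu_\rho$ has densities $(\rho,\rho)$ and so equals $\nu_\rho$.
\end{proof}

For Theorem~\ref{thm:local} we need a notion of the density at a given point and scale.

\begin{definition}
Let $\mathcal C_m(t,x)$ be the set of $\rho$ that attain the second minimum in \eqref{eq:HL} for $S_mh_{t-m}(x)$. Put $\beta=\alpha/r$. For $z\in\R^2$ and a closed set $\cR\subset[0,1]$, let $\mathsf H(z,m,\cR)$ be the following event: whenever $m'\in[m,2m]$ and $\|z'-z\|_\infty\leq m$, every element of $\mathcal C_{m'}(z')$ is within $C_1m^{-\beta}$ of $\cR$. Here $C_1$ is a large constant.
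\end{definition}

We call a Lipschitz function $H(t,x)$ an \textbf{a.e.\ solution} if $-\partial_xH\in[0,1]$ and $\partial_tH=f(-\partial_xH)$ almost everywhere. Every function $S_tH_0(x)$ is one, by \eqref{eq:gradient} below.

\begin{proposition}\label{prop:descent}
Suppose that $h^N_{Nt}(Nx)/N$ converges in probability to an a.e.\ solution $H$, uniformly on a neighborhood of a point $z_0$ with positive time coordinate. Suppose that $-\partial_xH\in\cR$ a.e.\ on this neighborhood, and that $z_N/N\to z_0$. Then for every $m\geq1$,
\[
\liminf_{N\to\infty}\Pb[\mathsf H(z_N,m,\cR)\text{ holds for }\eta^N]\geq1-Ce^{-m^{1/3}}.
\]
The constants $C$ and $C_1$ depend only on the rates.
\end{proposition}

This is proved in Section~\ref{sec:events}.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\mu$ be a subsequential limit. By Lemma~\ref{lem:time} it is stationary, so it is a mixture of the measures in Theorem~\ref{thm:main}. In particular $\mu$-a.e.\ $\eta$ has densities $\rho_\pm(\eta)$. It suffices to show that these lie in $\cR(t,x)$.

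By Proposition~\ref{prop:effective}, the rescaled height functions converge locally uniformly in probability to the Hopf--Lax solution from $H_0$. Let $\cR$ be a closed neighborhood of $\cR(t,x)$, and apply Proposition~\ref{prop:descent} with $z_N=(t_N+m,x_N\pm2\Lambda m)$. The set $\mathcal C_m(z_N)$ is a function of finitely many coordinates of $\eta^N_{t_N}(x_N+\cdot)$. So with $\mu$-probability at least $1-Ce^{-m^{1/3}}$, all minimizing densities for $S_mh_0(\pm2\Lambda m)$ are within $C_1m^{-\beta}$ of $\cR$.

As $m\to\infty$, the function $h_0(m\,\cdot)/m$ becomes linear on each half-line, with slope $-\rho_\pm(\eta)$. For a linear function of slope $-u$, the only minimizing density in \eqref{eq:HL} is $u$. Hence the minimizers converge to $\rho_\pm(\eta)$, and $\rho_\pm(\eta)\in\cR$. Now shrink $\cR$.
\end{proof}

\section{From hydrodynamic events to the state at infinity}\label{sec:infinity}

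In this section we prove Theorem~\ref{thm:infinity}. Fix an extremal stationary measure $\mu$, and consider the stationary process with this law. The next proposition is proved in Section~\ref{sec:events}.

\begin{proposition}[Hydrodynamic Events]\label{prop:events}
The measure $\mu$ has constant densities $\rho_-\leq\rho_+$, and $f(\rho_-)=f(\rho_+)$. Put $\bar\rho=(\rho_-+\rho_+)/2$, and let $X_t$ be the leftmost maximizer of $h_t(x)+\bar\rho x$ on $[-n,n]$. For $1\leq m\leq n$, with probability at least $1-Cn^2e^{-m^{1/3}}$, the following hold for all $0\leq s\leq t\leq n$ and $-n\leq x\leq y\leq n$:
\begin{align}
|h_t(x)-h_s(x)-f(\rho_+)(t-s)|&\leq Cm^{-\beta}(t-s)+Cm,\label{eq:time}\\
|h_t(x)-h_t(y)-\rho_\pm(y-x)|&\leq Cm^{-\beta}(y-x)+Cm.\label{eq:space}
\end{align}
Here \eqref{eq:space} is asserted with $\rho_-$ when $y\leq X_t$, and with $\rho_+$ when $x\geq X_t$.
\end{proposition}

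We study the right side of the system and write $\rho=\rho_+$. For a large integer $L$ put
\[
\ell=\lceil L^{1/50}\rceil,\qquad\theta=L^{-9/10},\qquad T=L^M,\qquad n=\lceil T\log^2T\rceil,
\]
with $M\geq2$ to be fixed below. A quantity is \textbf{negligible} if it is $O(L^{-K})$ for every $K$.

\subsection{Following the shock}
We run the finite system from $\mu$ during $[0,T]$. The variable $X_t$ always refers to the infinite system with the same clocks.

Suppose $\rho_-<\rho_+$. Let $Y_0$ be the point of $\llbracket-n/4,n/4\rrbracket$ nearest to $X_0$. At a small constant rate $\delta\leq1$, let $Y$ jump one step. It jumps to the right if the density in $(Y-L,Y+L]$ is below $\bar\rho$, and to the left otherwise. Jumps out of $[-n,n]$ are suppressed. Define
\begin{gather*}
w_x=L^{-1}\exp\big(-\theta\operatorname{dist}(x-Y,[3L,15L])\big),\\
\omega_x=e^{-|x|/T}w_x,\qquad \psi_x=e^{-|x|/T}\sum_{y\leq x}w_y.
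\end{gather*}
Both $\omega$ and $\psi$ are $2\theta$-regular weights. They are negligible for $x\leq Y+2L$ and for $|x|\geq n/5$. Moreover,
\begin{equation}\label{eq:weights}
\psi_x\leq C,\qquad\sum_x\omega_x\leq C,\qquad\omega_x\leq\theta\psi_x,\qquad\psi_x-\psi_{x-1}=\omega_x+O(\psi_x/T).
\end{equation}
If $\rho_-=\rho_+$, we omit $Y$ and take $\omega_x=0$ and $\psi_x=e^{-|x|/T}$. Then \eqref{eq:weights} still holds. In both cases we obtain full support by replacing the initial state with a uniform one with probability $e^{-T}$.

Let $\mathsf E_L$ be the event that the density is below $\bar\rho$ in $(-2L,-L]$ and above $\bar\rho$ in $(L,2L]$. If $\rho_-<\rho_+$, then $\mu$-a.s.\ it holds for all large $L$.

\begin{lemma}\label{lem:track}
The following hold uniformly in $t\leq T$.
\begin{itemize}
\item[(i)] If $\bar\eta_x$ is defined with any block length $\ell'\in[\ell,T]$, then $\av{\ind\{|\bar\eta-\rho|>(\ell')^{-\beta/3}\}}_\psi$ is negligible.
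\item[(ii)] Let $\rho_-<\rho_+$. Outside an event of negligible probability, $\eta_t\in\mathsf E_L$ implies $\omega_x\geq1/(2L)$ for all $x\in[6L,12L]$.
\end{itemize}
\end{lemma}

\begin{proof}
We discard events of negligible probability. In particular, the finite and infinite systems agree on $[-n/2,n/2]$.

Let $\rho_-<\rho_+$, and use Proposition~\ref{prop:events} with $m=\sqrt L$. By \eqref{eq:time}, the number of particles in any interval changes by $o(L)$ in time $L$. By \eqref{eq:space}, it follows that $X$ moves by $o(L)$ in that time. Also by \eqref{eq:space}, a jump of $Y$ from a point of $[-n/3,n/3]$ is directed towards $X$ whenever $|Y-X|\geq L/10$.

Divide time into intervals of length $L/20$. In each of them, $Y$ makes between $\delta L/40$ and $L/10$ jumps. Suppose $|Y-X|\leq L/2$ at the start of an interval. If this distance is at most $L/4$, it is at most $L/2$ at the end. Otherwise it stays above $L/10$, every jump is towards $X$, and the distance has decreased at the end. Hence $|X_0|\leq n/4$ implies $|Y_t-X_t|\leq L$ for all $t\leq T$. If $|X_0|>n/4$, then $X_t$ and $Y_t$ both stay above $n/5$ or both stay below $-n/5$.

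In all cases, every $x$ with $|x|\leq n/5$ and $x\geq Y_t+2L$ lies to the right of $X_t$. Other sites have negligible weight. So (i) follows from \eqref{eq:space} with $m=\sqrt{\ell'}$. If $\rho_-=\rho_+$, it follows from \eqref{eq:space} directly. On $\mathsf E_L$, \eqref{eq:space} forces $|X_t|\leq2L$. Then $|Y_t|\leq3L$, which gives (ii).
\end{proof}

\begin{lemma}\label{lem:far}
There is $c_0\in(0,\frac12)$, independent of $M$, such that for large $L$,
\[
\int_0^T\av{\|p-\nu_\rho\|^{1/2}}_\psi\,dt\leq T^{2-c_0}.
\]
\end{lemma}

\begin{proof}
Use Lemmas~\ref{lem:block} and~\ref{lem:total} with the constant weight and block length $\ell'=\lceil T^{1/7}\rceil$. They give $\int_0^T\av{a+d^2}_1\,dt\leq CT^{2-1/7}\log^2T$. By \eqref{eq:exch},
\[
\|p_x-\nu_\rho\|\leq d_x+C\sqrt{a_x}+C\,\E[\,|\bar\eta_x-\rho|\,|\F_x].
\]
Since $\psi\leq C$ and $\sum_x\psi_x\leq CT$, the claim follows from Lemma~\ref{lem:track}(i) and H\"older's inequality.
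\end{proof}

We now fix $M=2/c_0$, so that $T^{-c_0}=L^{-2}$. We return to the block length $\ell$, and write
\[
[b]_\psi=\frac1T\int_0^T\kappa(t)\av b_\psi\,dt,\qquad\kappa(t)=\min(t/T,1-t/T),
\]
and likewise for $\omega$.

\subsection{The entropy balance}
Fix $v\in(0,1)$ and write $i_x=i_x^v$. For $|y|\leq n-r$, the \textbf{entropy current} at $y$ is
\[
Q_y=\E\Big[g_y-\bar g(v)+\sum_{x=y-r+1}^{y-1}\cL_x(i_y+\dots+i_{x+r-1})\,\Big|\,\F_{y-r}\Big].
\]
For other $y$ put $Q_y=\qq(\rho|v)$.

\begin{lemma}\label{lem:Q}
Let $|y|\leq n-r$ and $x=y-r$. Then
\begin{equation}\label{eq:Qrough}
|Q_y-\qq(\rho|v)|\leq C\sum_{z=x}^y\E\big[D_z+\|p_z-\nu_\rho\|^{1/2}\big|\F_x\big].
\end{equation}
If $f'(v)<0$, there is $c_1>0$ such that
\begin{equation}\label{eq:Qfine}
Q_y\leq-c_1(u_x-v)^2+C\Big(d_x^2+\ind\{|u_x-v|>c_1\}+\sum_{z=x}^y\E[D_z|\F_x]\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $Q_y=\mathcal Q(p_x)$ for a fixed function $\mathcal Q$ that is smooth on positive laws. Suppose $p_x=\nu_u$. In the term for window $z$, the sum of the $i$'s is then a constant plus $\lambda(u)-\lambda(v)$ times the number of particles in $(y,z+r]$. So $\mathcal Q(\nu_u)=\qq(u|v)$ by \eqref{eq:q}. Lemma~\ref{lem:holder} now gives \eqref{eq:Qrough}.

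We claim that the derivative of $\mathcal Q$ vanishes at $\nu_v$. Perturb $\nu_v$ to $(1+\eps\varphi)\nu_v$ with $\nu_v(\varphi)=0$. Let $\varphi_z$ be the conditional mean of $\varphi$ under $\nu_v$ given the sites up to $z$. The coefficient of $\eps$ is
\[
\nu_v(g_y\varphi)+\sum_{z=y-r+1}^{y-1}\nu_v\big(\cL_z(\varphi_{z+r}-\varphi_y)\big)
=\nu_v(g_y\varphi)+\nu_v\big((g_{y-r+1}-g_y)(\varphi-\varphi_y)\big).
\]
This is zero, because $g_{y-r+1}$ depends only on sites up to $y$, while $g_y$ is independent of them.

Hence, if $d_x$ and $|u_x-v|$ are small, then $Q_y\leq\qq(u_x|v)+Cd_x(d_x+|u_x-v|)$. Since $\qq(u|v)=\frac12\lambda'(v)f'(v)(u-v)^2+O(|u-v|^3)$, this gives \eqref{eq:Qfine}. If either quantity exceeds $c_1$, then \eqref{eq:Qfine} follows from \eqref{eq:Qrough}.
\end{proof}

\begin{lemma}\label{lem:balance}
For large $L$, with constants independent of $\delta$,
\begin{equation}\label{eq:balance}
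c[D]_\psi\leq[Q-\qq(\rho|v)]_\omega+C\delta\big[\,|\es(u|v)-\es(\rho|v)|\,\big]_\omega+CL^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
We differentiate $V(t)=\av{i-\es(\rho|v)}_\psi$. The weights do not depend on $\eta$. So Lemma~\ref{lem:production} and summation by parts bound the contribution of the moves by
\[
-e^{-2}\av D_\psi+\sum_y\E\big[(\psi_y-\psi_{y-1})(Q_y-\qq(\rho|v))\big]
\]
plus terms within $2r$ of the ends. By Lemma~\ref{lem:holder}, those terms are at most $C\partial(\psi)+C\theta\av D_\psi$. By \eqref{eq:weights} and \eqref{eq:Qrough}, replacing $\psi_y-\psi_{y-1}$ with $\omega_y$ costs at most $CT^{-1}\av{D+\|p-\nu_\rho\|^{1/2}}_\psi$.

Consider a jump of $Y$, and mark the quantities after it by primes. For $x\geq Y+L$ its rate is $\F_x$-measurable, and
\[
\E[i'_x|\F_x]=\es(u_x|v)-\es(u_x|u_x')\leq\es(u_x|v).
\]
As $|\psi'_x-\psi_x|\leq C\omega_x$, these sites contribute at most $C\delta\av{|\es(u|v)-\es(\rho|v)|}_\omega$. Sites $x<Y+L$ contribute a negligible amount, since their weights are negligible, $i'_x\leq C$, and $\E[\,|i_x|\,|\F_x]\leq C$.

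Multiply by $\kappa(t)/T$ and integrate by parts in time. Because $|\es(u|v)-\es(\rho|v)|\leq C|u-\rho|^{1/2}$, Lemma~\ref{lem:far} gives $T^{-2}\int_0^T|V|\,dt\leq CL^{-2}$. Lemmas~\ref{lem:far} and~\ref{lem:total} give the same bound for the replacement cost.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:infinity}}
The statement on densities is part of Proposition~\ref{prop:events}. Reflecting space and exchanging particles with holes preserves (A1)--(A3). So every estimate on the right side has a counterpart on the left.

\medskip
\textbf{Case (a).} Take $v=\frac12$. Since $\omega=0$, \eqref{eq:balance} and \eqref{eq:a} give $[a]_\psi\leq C\ell^5L^{-2}\to0$. Fix an interval $(x,x+k]$. By convexity, $\E a_x$ bounds the squared Hellinger distance between the law on this interval and any permutation of that law. This law differs negligibly from the marginal of $\mu$. So $\mu$ is exchangeable. By de Finetti's theorem and the value of the density, $\mu=\nu_\rho$.

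\medskip
\textbf{Case (b).} Take $v=\rho$. Strict concavity and $f(\rho_-)=f(\rho_+)$ give $f'(v)<0$. By \eqref{eq:exch},
\[
\ind\{|u_x-\rho|>c_1\}\leq Ca_x+C\,\Pb\big[|\bar\eta_x-\rho|>c_1/4\,\big|\F_x\big].
\]
Insert this in \eqref{eq:Qfine}. Then apply Lemma~\ref{lem:block} with the weight $\omega$, Lemma~\ref{lem:track}(i), and the bound $\omega\leq\theta\psi$. This gives
\[
[Q]_\omega\leq-(c-C/\ell)[(u-\rho)^2]_\omega+C\ell^5\theta[D]_\psi+CL^{-2}.
\]
Here $\ell^5\theta\to0$ and $\es(u|\rho)\leq C(u-\rho)^2$. If $\delta$ is small enough, \eqref{eq:balance} therefore yields
\begin{equation}\label{eq:key}
[(u-\rho)^2]_\omega\leq CL^{-2}.
\end{equation}

Let $\hat u_x$ be the conditional probability under $\mu$ that $x+1$ is occupied, given the sites in $\llbracket-x,x\rrbracket$. The argument is the same for $\llbracket-x-1,x\rrbracket$. For $x\geq6L$ these sites determine $\mathsf E_L$. The quantity $\mu(\ind_{\mathsf E_L}(\hat u_x-\rho)^2)$ is a sum of terms $(\mu(\zeta1)-\rho\mu(\zeta))^2/\mu(\zeta)$. It is therefore Lipschitz in the marginal of $\mu$, and changes negligibly when $\mu$ is replaced by the law of the finite system at time $t$. By Jensen's inequality, it can then only increase when we condition on all of $\F_x$. So \eqref{eq:key} and Lemma~\ref{lem:track}(ii) give
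\[
\sum_{x=6L}^{12L}\mu\big(\ind_{\mathsf E_L}(\hat u_x-\rho_+)^2\big)\leq C/L.
\]
Summing over $L=2^k$ shows that $\sum_{x\geq0}(\hat u_x-\rho_+)^2<\infty$, $\mu$-a.s. The same holds on the left.

We conclude by the criterion of Kabanov, Liptser and Shiryaev \cite[Section VII.6]{Shi}, whose proof in our case is short. Reveal the sites in the order $0,1,-1,2,-2,\dots$. Stop once the sum of the squared differences between the conditional probabilities under $\mu$ and under $\pi$ exceeds $K$. The law that follows $\mu$ until then, and $\pi$ afterwards, has relative entropy at most $C(K+1)$ with respect to $\pi$. It agrees with $\mu$ on the event that we never stop, whose probability tends to $1$ as $K\to\infty$. Hence $\mu\ll\pi$.

\medskip
\textbf{Case (c).} Now $\rho=1$, and we take $v=\frac12$. We estimate $\mathsf m=[1-u]_\omega$, the weighted density of holes. We have $\|p_x-\nu_1\|\leq2\sum_{j<2r}\E[1-u_{x+j}|\F_x]$ and $\sqrt z\leq Kz+1/K$. So \eqref{eq:balance} and \eqref{eq:Qrough} give, for every $K\in[1,L]$,
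\begin{equation}\label{eq:c1}
[D]_\psi\leq CK\mathsf m+C/K+CL^{-2}.
\end{equation}

Next differentiate $\av{1-u}_\psi=\sum_x\E[\psi_x(1-\eta(x+1))]$. Let $\jj_x$ be $\jj$ evaluated in window $x$. A move needs a hole in its window, and $\psi_{x+j}-\psi_x=j\omega_x+O(\theta\omega_x+\psi_x/T)$ for $j\leq r$. Integrating against $\kappa/T$ and using Lemma~\ref{lem:far}, we get
\begin{equation}\label{eq:c2}
[\jj]_\omega\leq C(\theta+\delta)\mathsf m+CL^{-2}.
\end{equation}
For a lower bound, expand $\jj$ in the hole variables $\check\xi_k=1-\xi_k$. This gives
\[
\jj(\xi)\geq\sum_kb_k\check\xi_k-C\sum_{k<l}\check\xi_k\check\xi_l,\qquad\sum_kb_k=-f'(1)>0.
\]
For $k<l\leq r<l'\leq\ell$, the definition of $a_x$ shows that
\[
\Pb[\text{holes at }x+k\text{ and }x+l\,|\F_x]\leq2\,\Pb[\text{holes at }x+k\text{ and }x+l'\,|\F_x]+2a_x.
\]
Average over $l'$ and use Lemma~\ref{lem:track}(i) and \eqref{eq:a}. The pairs of holes then contribute at most $o(1)\mathsf m+C\ell^5\theta[D]_\psi$, up to a negligible error. For small $\delta$, \eqref{eq:c2} therefore gives
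\[
\mathsf m\leq CL^{-4/5}[D]_\psi+CL^{-2}.
\]
Combine this with \eqref{eq:c1}, taking $K$ to be a small multiple of $L^{4/5}$. We obtain $\mathsf m\leq CL^{-8/5}$.

By Lemma~\ref{lem:track}(ii), the $\mu$-probability that $\mathsf E_L$ holds and $(6L,12L]$ contains a hole is at most $CL^{-3/5}$. By the Borel--Cantelli lemma along $L=2^k$, there are finitely many holes to the right of the origin. By symmetry there are finitely many particles to its left. \qed

\section{From effective hydrodynamics to hydrodynamic events}\label{sec:events}

In this section we deduce Propositions~\ref{prop:descent} and~\ref{prop:events} from Proposition~\ref{prop:effective}. We use two standard properties of $H(t,x)=S_th(x)$ for $t>0$. If $\rho$ is a minimizing density at $(t,x)$, then
\begin{equation}\label{eq:gradient}
\partial_xH=-\rho,\qquad\partial_tH=f(\rho),
\end{equation}
whenever the derivative in question exists. Indeed, $H$ is touched from above by the $C^1$ function $h(y)+G(t,x-y)$. Next, $G(t,\cdot)$ is strictly convex on $[tf'(1),tf'(0)]$, so the minimizing points $x-tf'(\rho)$ are ordered in $x$. Thus minimizing densities $\rho$ and $\rho'$ at points $x<x'$ satisfy Oleinik's inequality
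\begin{equation}\label{eq:oleinik}
f'(\rho')-f'(\rho)\leq(x'-x)/t.
\end{equation}
Finally, put $A(u,v)=f(v)+f'(v)(u-v)-f(u)$. As a function of $u$ this is a polynomial of degree at most $r$ with a fixed leading coefficient, and it increases away from $v$. Hence
\begin{equation}\label{eq:A}
c|u-v|^r\leq A(u,v)\leq|f'(u)-f'(v)|.
\end{equation}

\begin{lemma}\label{lem:step}
Let $m,\Delta\geq1$, and let $H$ be an a.e.\ solution on $[t-m,t]\times[x-\Lambda m,x+\Lambda m]$. Suppose $|h-H|\leq\Delta$ on this box and $h_t(x)\geq S_mh_{t-m}(x)-\Delta$. Then for each $\rho\in\mathcal C_m(t,x)$, the inequality $|\rho+\partial_xH|\leq C(\Delta/m)^{1/r}$ holds on a subset of the box of positive measure.
\end{lemma}

\begin{proof}
For $y\in[0,1]$, the hypotheses give
\[
H(t,x+y)-H(t-m,x+y-mf'(\rho))\geq m(f(\rho)-\rho f'(\rho))-3\Delta-2.
\]
The derivative of $H$ in the direction $(1,f'(\rho))$ is $f(\rho)-\rho f'(\rho)-A(-\partial_xH,\rho)$ almost everywhere. So the mean of $A(-\partial_xH,\rho)$ over the strip formed by these segments is at most $5\Delta/m$. Now use \eqref{eq:A}.
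\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
Consider the space-time boxes centered at $z_N$ with radii $5\Lambda2^jm$, for all $j\geq0$ with $2^jm\leq6\sigma N$. Choose the constant $\sigma>0$ so small that, after rescaling, they lie in the given neighborhood and at positive times. Apply Proposition~\ref{prop:effective} from the bottom of each box. With probability at least $1-Ce^{-m^{1/3}}$, its estimate holds in all of them, with error $C(2^jm)^{1-\alpha}$. We work on this event.

Take $\rho_0\in\mathcal C_{m_0}(z^0)$, with $m_0\in[m,2m]$ and $\|z^0-z_N\|_\infty\leq m$. Given $\rho_k\in\mathcal C_{m_k}(z^k)$, apply Lemma~\ref{lem:step} to the Hopf--Lax solution started from $h$ a time $3m_k$ before $z^k$. By \eqref{eq:gradient}, we obtain $\rho_{k+1}\in\mathcal C_{m_{k+1}}(z^{k+1})$ with
\[
2m_k\leq m_{k+1}\leq3m_k,\qquad\|z^{k+1}-z^k\|_\infty\leq\Lambda m_k,\qquad|\rho_{k+1}-\rho_k|\leq Cm_k^{-\beta}.
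\]
Inductively $\|z^k-z_N\|_\infty\leq2\Lambda m_k$. So each step takes place in one of our boxes, of radius $O(m_k)$.

Stop at the first $k$ with $m_k\geq\sigma N$. Apply Lemma~\ref{lem:step} once more, now to $NH(\cdot/N)$. With probability tending to one we may take $\Delta=o(N)$, and then $\operatorname{dist}(\rho_k,\cR)=o(1)$. The errors of the earlier steps sum to at most $Cm^{-\beta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:events}]
We extend the stationary process to all real times.

\medskip
\textbf{Step 1. Existence of the densities.} Apply Proposition~\ref{prop:effective} on the time interval $[-m^{1+\alpha},0]$. By \eqref{eq:gradient}--\eqref{eq:A}, the slope of the Hopf--Lax solution at time $0$ is nonincreasing on $[-2m,2m]$, up to an error $Cm^{-\beta}$. So almost surely, for all large $m=2^k$, the function $h_0(m\,\cdot)/m$ is within $m^{-c}$ of a concave function on $[-2,2]$.

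The bounded numbers $b_k=-h_0(2^k)/2^k$ therefore satisfy $b_{k+1}\geq b_k-C2^{-ck}$ for large $k$, and they converge to some $\rho_+$. Every limit of $h_0(2^k\cdot)/2^k$ is concave and takes the values $0,-\rho_+,-2\rho_+$ at $0,1,2$. Hence it is linear on $[0,2]$. This shows that the density on the right exists. The same argument applies on the left, and concavity gives $\rho_-\leq\rho_+$.

For fixed $t$ we have $h_t(x)-h_0(x)=o(|x|)$ almost surely. So the densities are conserved, and by extremality they are constant.

\medskip
\textbf{Step 2. The standing shock.} By Proposition~\ref{prop:effective}, $h_{Nt}(Nx)/N$ converges locally uniformly in probability to $\min_\pm\{tf(\rho_\pm)-x\rho_\pm\}$. By stationarity, the spatial increments of this limit do not depend on $t$. Hence $f(\rho_-)=f(\rho_+)$. Apply Proposition~\ref{prop:descent} with $z_N=(N,x)$ and use stationarity in time. For every $z\in\R^2$ this gives
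\[
\Pb\big[\mathsf H(z,m,\{\rho_-,\rho_+\})\big]\geq1-Ce^{-m^{1/3}}.
\]

\medskip
\textbf{Step 3. The estimates.} We may assume that $m$ is large. For $t\in[km,(k+1)m]$, let $H_k(t,\cdot)=S_{t-(k-1)m}h_{(k-1)m}$. By a union bound, the following holds on $[0,n]\times[-n,n]$ with the stated probability. The difference $|h-H_k|$ is at most $Cm^{1-\alpha}$, and all minimizing densities of $H_k$ are within $C_1m^{-\beta}$ of $\{\rho_-,\rho_+\}$.

By \eqref{eq:gradient}, $\partial_tH_k=f(\rho_+)+O(m^{-\beta})$. Summing over time intervals gives \eqref{eq:time}. If $\rho_-=\rho_+$, then \eqref{eq:space} also follows from \eqref{eq:gradient}. Otherwise, \eqref{eq:oleinik} shows that a minimizing density near $\rho_+$ cannot be followed, within distance $cm$ to its right, by one near $\rho_-$. So there is a point of $[-n,n]$ such that $-\partial_xH_k(t,\cdot)$ is near $\rho_-$ to its left and near $\rho_+$ to its right. This point is within $Cm$ of $X_t$, which gives \eqref{eq:space}.
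\end{proof}

\section{Effective hydrodynamic estimates}\label{sec:effective}

We prove Proposition~\ref{prop:effective} by comparing the height function with smooth barriers. With $A$ as in Section~\ref{sec:events}, define
\[
B(u,v)=(f(u)-f(v))\es(u|v)-(u-v)\qq(u|v)
=-\frac12\int_v^u\!\!\int_v^u(\lambda(a)-\lambda(b))(f'(a)-f'(b))\,da\,db.
\]
Concavity gives $B\geq0$, and integrability of $\lambda$ gives $B\leq C$. Put $m=|f'(u)-f'(v)|$, and restrict the integral to $a$ within $cm$ of $u$ and $b$ within $cm$ of $v$. This shows that $B\geq cm^4\geq cA^4$. Consequently,
\begin{equation}\label{eq:AB}
\theta(\gamma A-B)\leq C\eps|\theta|\gamma\qquad\text{if }\theta>0,\ \gamma=\eps^3,\quad\text{or if }\theta<0,\ \gamma=\eps^{-1}.
\end{equation}

\begin{lemma}[Comparison with a Barrier]\label{lem:barrier}
Let $\eps$ be small and $\theta=\pm\eps^{150}$. Run the finite system, without $Y$, from a deterministic configuration. Let $\phi$ be $C^1$ on $[0,T]\times[-n,n]$ and put $v=-\partial_x\phi$. Suppose that $v$ takes values in $[\eps,1-\eps]$, that it is $\theta^2$-Lipschitz in $(t,x)$, and that $|\partial_t\phi-f(v)|\leq\eps$. Suppose also that $\theta(\phi(t,x)-h_0(x))\leq0$ when $t=0$ or $|x|=n$. Then
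\[
\E\,e^{\theta(\phi(T,0)-h_T(0))}\leq C\eps^{-4}(n+T)\,e^{C\eps|\theta|T}.
\]
\end{lemma}

\begin{proof}
The heights at $\pm n$ do not change in time. Mix the initial law with a small multiple of the uniform law, keeping $h(-n)$ fixed. We let this multiple tend to zero at the end.

Put $v_x=v(t,x)$ and $\psi_x=e^{\theta(\phi(t,x)-h_t(x))}$. This is a $|\theta|$-regular weight, and we drop it from the brackets. Take $\ell=\lceil\eps^{-20}\rceil$ and $\gamma$ as in \eqref{eq:AB}, and set
\[
V(t)=\sum_x\E[\psi_x(i_x^{v_x}+\gamma)]=\av{\es(u|v)+\gamma}.
\]
Write $\mathrm{Err}$ for any quantity bounded by a constant times
\[
\eps|\theta|V+|\theta|\av D+\eps^{-1}\big(|\theta|\av{d^{1/2}}+\theta^2\av1+\partial(\psi)\big).
\]
In window $x$, put $y_k=\eta(x+k)-v_x$. For $j\leq r$ we have
\begin{equation}\label{eq:expand}
\psi_{x+j}=\psi_x\big(1+\theta(y_1+\dots+y_j)+O(\theta^2)\big).
\end{equation}
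When applying $\cL_x$, we replace $v_{x+j}$ by $v_x$ for $j<r$, at total cost $\mathrm{Err}$. Lemma~\ref{lem:production} then bounds $V'$, for almost every $t$, by $-e^{-2}\av D+\mathrm{Err}$ plus the following four terms.

\smallskip
\emph{1. The time dependence of $\phi$ and $v$.} This contributes $\theta\av{f(v)(\es(u|v)+\gamma)}+\mathrm{Err}$.

\smallskip
\emph{2. The effect of the moves on $\gamma\av1$.} By \eqref{eq:expand}, $\cL_x\sum_y\psi_y=\psi_x(-\theta\jj_x+O(\theta^2))$. This contributes $-\theta\gamma\av{f(u)}+\mathrm{Err}$.

\smallskip
\emph{3. The gradient terms.} Summation by parts turns $\sum_x\E[\psi_x(g_x-g_{x+1})]$ into the sum of $\E[(\psi_{x+1}-\psi_x)g_{x+1}]$ and boundary terms. Since $g_{x+1}$ does not involve site $x+1$, this contributes $\theta\av{(u-v)\bar g(u)}+\mathrm{Err}$.

\smallskip
\emph{4. The last sum in Lemma~\ref{lem:production}.} By \eqref{eq:expand} and Lemma~\ref{lem:holder}, at cost $\mathrm{Err}$ we may evaluate it with the law $\nu_u$ in the window, where $u=u_x$ and $v=v_x$. Then $i^v_{x+j}=b_1y_{j+1}+b_0$, with $b_1=\lambda(u)-\lambda(v)$ and $b_0=\es(u|v)-b_1(u-v)$. So we need the mean drift of
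\[
\sum_{j=1}^{r-1}(y_1+\dots+y_j)(b_1y_{j+1}+b_0)=b_1\sum_{k<l\leq r}y_ky_l+b_0\sum_{k\leq r}(r-k)y_k.
\]
The first sum on the right is symmetric, so moves preserve it. The second has mean drift $-f(u)$. The contribution is $-\theta\av{b_0f(u)}+\mathrm{Err}$.

\smallskip
Adding the four terms and using \eqref{eq:q}, we find
\[
V'\leq-e^{-2}\av D+\theta\av{\gamma A(u,v)-B(u,v)}+\theta\av{(u-v)k(v)}+\mathrm{Err},\qquad k=\bar g-\gamma f'.
\]
By \eqref{eq:expand}, the term containing $k$ equals $\sum_x\E[(\psi_{x+1}-\psi_x)k(v_x)]+\mathrm{Err}$. Summation by parts shows that this is itself $\mathrm{Err}$.

Since $d^{1/2}\leq\ell^{-1/4}+\ell^{3/4}d^2$, Lemma~\ref{lem:block} gives $\av{d^{1/2}}\leq C\ell^{-1/4}\av1+C\ell^6\av D+C\ell^2\partial(\psi)$. Now $\eps^{-1}\ell^{-1/4}\leq\eps\gamma$, and $\eps^{-1}|\theta|\ell^6$ is small. So the dissipation absorbs all terms containing $D$. With \eqref{eq:AB} we obtain
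\[
V'\leq C\eps|\theta|V+C\eps^{-1}\partial(\psi).
\]
As the uniform part of the initial law is removed, $V(0)$ is eventually at most $Cn/\eps$ and $\partial(\psi)$ is eventually at most $3$. The claim follows from Gr\"onwall's inequality and $V\geq\eps^3\E\psi_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:effective}]
We may assume that $T$ is large. We first estimate $h_T(0)$. Let $\eps=T^{-1/400}$ and $n=\lceil C_0T\rceil$, with $C_0\geq2\Lambda$ so large that we can use the finite system.

Write $\mathcal H=S_Th_0(0)=h_0(y_*)+G(T,-y_*)$ with $|y_*|\leq\Lambda T$. When $t=0$ or $|x|=n$,
\begin{equation}\label{eq:sandwich}
\mathcal H-G(T-t,-x)\leq h_0(x)\leq h_0(y_*)+G(t,x-y_*).
\end{equation}
For $t=0$ this follows from \eqref{eq:HL} and the bounds on the slope of $h_0$. For $|x|=n$ the outer terms do not depend on $t$, because $G(t,x)=\max(-x,0)$ when $|x|\geq\Lambda t$.

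To smooth these two barriers, set
\[
G_\eps(t,x)=\max_{\rho\in[\eps,1-\eps]}\big\{(t+\eps T)(f(\rho)-\eps\rho^2)-x\rho\big\}.
\]
The maximizer $v$ is a $\frac1{2\eps}$-Lipschitz function of $x/(t+\eps T)$, and it is constant on each side of a bounded interval. So its Lipschitz constant in $(t,x)$ is at most $C/(\eps^2T)\leq\eps^{300}$. Also $\partial_xG_\eps=-v$ and $\partial_tG_\eps=f(v)-\eps v^2$, and $|G_\eps-G|\leq C_2\eps T$ on the relevant range. By \eqref{eq:sandwich}, Lemma~\ref{lem:barrier} applies to
\begin{align*}
\phi&=\mathcal H-G_\eps(T-t,-x)-C_2\eps T&&\text{with }\theta>0,\\
\phi&=h_0(y_*)+G_\eps(t,x-y_*)+C_2\eps T&&\text{with }\theta<0.
\end{align*}
Both equal $\mathcal H+O(\eps T)$ at $(T,0)$. Markov's inequality gives, uniformly in the initial configuration,
\[
\Pb\big[|h_T(0)-S_Th_0(0)|>CT^{1-1/400}\big]\leq C\eps^{-4}Te^{-\eps^{151}T}+Ce^{-cT}\leq e^{-\sqrt T}.
\]

By the Markov property and a union bound, the same accuracy holds simultaneously for all integers $s,t,x$ in the stated range with $t-s\geq T^{9/10}$, outside an event of probability $e^{-T^{1/3}}$. Poisson tail bounds give a second event of the same probability, outside of which no height $h(x)$ with $|x|\leq2\Lambda T$ changes by more than $CT^{9/10}$ in a time interval of length $T^{9/10}$. The map $S_t$ is a contraction in the supremum norm, has range $\Lambda t$, and satisfies $|S_th-S_{t'}h|\leq C|t-t'|$. This covers the remaining values of $s,t,x$.
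\end{proof}

\appendix
\section{Limits in time are stationary}

We need the theorem of \cite{Mou,RV} uniformly in the initial law. We recall the entropy argument of \cite{RV}, which gives this.

\begin{lemma}\label{lem:time}
Let $\mathcal P_t$ be the semigroup of the process. For any laws $\mu_N$ and any $t_N\to\infty$, every weak limit point of $\mu_N\mathcal P_{t_N}$ is stationary.
\end{lemma}

\begin{proof}
The process is Feller. So it suffices to show that $\|\mathcal P_{t+\tau}F-\mathcal P_tF\|_\infty\to0$ as $t\to\infty$, for local $F$ and fixed $\tau>0$. At time $s\in[0,t]$, multiply all clock rates by $1+b(s)$, where
\[
b(s)=\frac{\tau}{(t-s+\sqrt t)\log(1+\sqrt t)}.
\]
Since $\int_0^tb=\tau$, the accelerated process at time $t$ has the law of the original process at time $t+\tau$.

Consider the cone $|x|\leq C(t-s+\sqrt t)$. For both processes, with probability tending to one, deleting all clock rings outside the cone does not change $F(\eta_t)$ for any initial configuration. The relative entropy between the two families of clocks inside the cone is at most
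\[
C\int_0^tb(s)^2(t-s+\sqrt t)\,ds=\frac{C\tau^2}{\log(1+\sqrt t)}.
\]
This tends to zero, and Pinsker's inequality completes the proof.
\end{proof}

\end{document}
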